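# Pro-$p$ rigidity of pseudo-Anosov maps and the pro-$p$ curve complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for any one prime $p$, a pseudo-Anosov mapping class is determined up to conjugacy by its outer action on the pro-$p$ completion of the surface group. More precisely, every outer automorphism conjugating it to a mapping class is itself a mapping class, up to a limit of powers of the given map. We also prove that a pseudo-Anosov map has no periodic point in the pro-$p$ curve complex, answering a question of Wilkes.

## Introduction

Let $\Sigma$ be a compact orientable surface of negative Euler characteristic, and let $G$ be the pro-$p$ completion of its fundamental group. The extended mapping class group $\mathrm{Mod}^\pm(\Sigma)$ is a small part of $\mathrm{Out}(G)$. Wilkes [Wil17] classified pro-$p$ PD$^2$ pairs and used the classification to construct a pro-$p$ curve complex $\gimel(\Sigma)$, acted on by the outer automorphisms which respect the boundary. He asked what this action reveals about a mapping class, and specifically whether a pseudo-Anosov map can have a fixed point.

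We will show that it cannot, and that the action on $G$ remembers a pseudo-Anosov map $\phi$ completely. The following hold for every prime $p$.

- No non-trivial power of $\phi$ fixes a non-trivial non-peripheral conjugacy class of $G$ (Theorem 6.1) or a point of $\gimel(\Sigma)$ (Theorem 6.2).
- If $\psi\in\mathrm{Out}(G)$ respects the boundary and $\psi\phi\psi^{-1}$ is a mapping class, then $\psi\in\mathrm{Mod}^\pm(\Sigma)\cdot\overline{\langle\phi\rangle}$ (Theorem 6.3). In particular $\psi\phi\psi^{-1}$ is conjugate to $\phi$ by a mapping class.

The second statement is a pro-$p$ form of Mostow rigidity for hyperbolic surface bundles over a fixed circle.

The closest earlier results concern the full profinite completion. Wilton and Zalesskii [WZ17] showed that it detects hyperbolicity of closed 3-manifolds. Liu showed that it determines mapping classes [Liu23a] and hyperbolic 3-manifolds [Liu23b] up to finite ambiguity. Xu [Xu26] proved that lattices in $\mathrm{PSL}_2(\mathbb C)$ are profinitely rigid among themselves, and that completion does not enlarge their outer automorphism groups. This line of work rests on the theorems of Agol and Wise, which supply covers that a pro-$p$ completion need not see. We do not use those theorems.

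From Liu we take the idea of matching periodic orbits by twisted Lefschetz numbers. In a pro-$p$ group, orbits of opposite index might become conjugate and cancel. Section 2 rules this out using surface braid groups, and Section 3 deduces that the completed mapping torus contains no torus. Section 4 shows that a matching of orbits which respects their linking comes from a homeomorphism, using a construction of Fried [Fri83]. Section 5 shows that linking is automatically respected. Restoring punctures group-theoretically, as we do there, is in the spirit of Mochizuki's cuspidalisation [Moc07]. Section 6 assembles the main theorems.

**Conventions.**

- Surfaces are compact, connected and orientable, with negative Euler characteristic. Punctures are treated as boundary circles. From Section 1.2 to Section 5, $\Sigma$ is closed.
- We write $\Gamma=\pi_1\Sigma$. We regard $\mathrm{Mod}^\pm(\Sigma)$ as a subgroup of $\mathrm{Out}(G)$, as we may by [Par09]. Isotopies need not fix the boundary.
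- Pseudo-Anosov maps preserve orientation.
- Subgroups, homomorphisms and cocycles of pro-$p$ groups are closed or continuous as appropriate.
- $N$ denotes a term of the Frattini series of $G$, possibly $G$ itself, and $\Sigma_N$ the corresponding cover.
- $K$ denotes a sufficiently large finite extension of $\mathbb Q_p$, and $\varepsilon^2=0$.
- Objects attached to a second map $\phi'$ carry a prime.

## 1 Preliminaries

### 1.1 Mapping tori

We use the following standard facts; see [Ser97, Section I.4] and [And74]. The group $\Gamma$ embeds in $G$, and the two have the same cohomology with coefficients in finite $p$-primary $G$-modules. The group $G$ is torsion-free, its open subgroups are centre-free, and centralisers of non-trivial elements are procyclic. If $\Sigma$ is closed then $G$ is an orientable PD$^2$ group. An extension with kernel $\Gamma$ remains exact after pro-$p$ completion if it acts on $H_1(\Gamma;\mathbb F_p)$ through a $p$-group.

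Call an orientation-preserving homeomorphism $f$ *unipotent* if it acts unipotently on $H_1(\Sigma;\mathbb F_p)$. The fundamental group $\pi_f=\Gamma\rtimes\mathbb Z$ of its mapping torus then has pro-$p$ completion $\Pi_f=G\rtimes\mathbb Z_p$. We call the projection to $\mathbb Z_p$ the *degree*.

The elements of $\pi_f$ of degree $n$ are the lifts of $f^n$ to the universal cover $\widetilde\Sigma$. The group $G\pi_f$ acts on $\widehat\Sigma=\varprojlim\Sigma_N\supseteq\widetilde\Sigma$, and $G$ acts simply transitively on each fibre over $\Sigma$. So a point $x\in\widehat\Sigma$ over $\mathrm{Fix}(f^n)$ is fixed by a unique element $t_{x,n}$ of degree $n$, written $t_x$ when $n$ is clear. For $x\in\Sigma$ this element is defined up to conjugation by $G$.

Given $N$, if $r$ is a large power of $p$ then all elements of degree one have the same $r$th power in $\Pi_f/N$, and this power is central. It defines a canonical lift $f_N^r$ of $f^r$ to $\Sigma_N$.

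The *Reidemeister trace* of $f$ is the formal sum of conjugacy classes of $\Pi_f$
$$\mathcal R(f)=\sum_x \mathrm{ind}(x)\,[t_x],$$
with one term for each Nielsen class of fixed points. Elements of degree one are conjugate in $\Pi_f$ if and only if they are conjugate by $G$. For a finite-dimensional representation $W$ of $\Pi_f$ over $K$, and $t$ of degree $n\geq1$, the twisted Lefschetz formula [Jia96] reads
$$\sum_i(-1)^i\,\mathrm{tr}\big(t\mid H^i(G;W)\big)=\sum_{x}\mathrm{ind}(x)\,\mathrm{tr}(t_{x,n}\mid W),\tag{1}$$
where $x$ runs over the Nielsen classes of $f^n$. The same formula holds over $K[\varepsilon]$, with traces taken on a finite free cochain complex.

**Proposition 1.1.** *A degree-preserving isomorphism $\Pi_f\to\Pi_{f'}$ carries $\mathcal R(f^n)$ to $\mathcal R(f'^n)$ for all $n\geq1$.*

*Proof.* It restricts to an isomorphism $\Pi_{f^n}\to\Pi_{f'^n}$ and preserves the left side of (1). Characters of finite quotients separate finite linear combinations of conjugacy classes. ∎

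### 1.2 Pseudo-Anosov maps

For the following facts see [FLP79], [FM11] and [Iva92]. A pseudo-Anosov map $\phi$ is affine in a singular flat structure. A regular fixed point has index $-1$ or $+1$ according as $\phi$ preserves or reverses the orientation of its unstable leaf. A fixed singularity with $k\geq3$ prongs has index $1-k$ if the prongs are not rotated, and $1$ otherwise. A lift of $\phi$ to $\widetilde\Sigma$ has at most one fixed point.

Infinite half-leaves are dense. As $n\to\infty$, the set $\mathrm{Fix}(\phi^n)$ becomes dense and the number of orbits of least period $n$ tends to infinity. A mapping class conjugating one pseudo-Anosov class to another contains a unique homeomorphism conjugating the maps themselves. The stabiliser in $\mathrm{Mod}^\pm(\Sigma)$ of the pair of invariant foliations is virtually cyclic.

**Definition 1.2.** A pseudo-Anosov map $\theta$ is *saturated* if it acts trivially on $H_1(\Sigma;\mathbb F_p)$ and every mapping class in $\overline{\langle\theta\rangle}\leq\mathrm{Out}(G)$ is a power of $\theta$.

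If $\phi$ acts trivially on $H_1(\Sigma;\mathbb F_p)$ then $\overline{\langle\phi\rangle}\cong\mathbb Z_p$. The mapping classes in this group form a torsion-free subgroup of the centraliser of $\phi$, and hence a cyclic group. Thus $\phi=\theta^\ell$ with $\theta$ saturated and $\ell>0$ prime to $p$.

### 1.3 Closed orbits

Let $f$ be pseudo-Anosov. For a finite $f^r$-invariant set $A$, let $M_r(A)$ be the mapping torus of $f^r$ on $\Sigma\smallsetminus A$, and put $M(A)=M_1(A)$. If $r\mid n$, a point $z\in\mathrm{Fix}(f^n)\smallsetminus A$ gives a closed orbit of length $n$. Write $[z]$ for its homology class. The rational class $\langle z\rangle=[z]/n$ does not depend on $n$.

Let $X$ be a finite set of regular fixed points. A *cycle* on $X$ is a non-empty cyclic sequence of points $h_1,\dots,h_k\notin X$ such that the orbit of $h_a$ converges backwards to some $x_a\in X$ and forwards to $x_{a+1}$. A sequence $z_j\in\mathrm{Fix}(f^{n_j})$ *follows* this cycle if there are cyclically ordered times $s_1,\dots,s_k$ modulo $n_j$, depending on $j$ and with gaps tending to infinity, such that
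$$\mathrm{dist}(f^sz_j,\,f^{s-s_a}h_a)\to0$$
uniformly in $s$, where $s_a$ is the time nearest to $s$.

The set $X$ together with the orbits of the $h_a$ is a compact hyperbolic set containing no singularity. We have three standard facts.

**(S1)** For any choice of times with gaps tending to infinity, some sequence follows the cycle. This is the closing lemma [KH95, Theorem 6.4.15].

**(S2)** Let $O$ be a union of small linearising boxes about the points of $X$. Suppose $n_j\to\infty$ and $z_j$ spends a bounded number of its $n_j$ iterates outside $O$. Then a subsequence lies in $X$ or follows a cycle. To see this, group the exceptional times into bounded clusters with diverging gaps, and take a limit point of each cluster.

**(S3)** A sequence following a cycle eventually leaves every finite set of periodic points. If $A$ misses $X$ and $r\mid n_j$, its closed orbit is eventually homotopic in $M_r(A)$ to the loop made by joining the corresponding pieces of the orbits of the $h_a$. So if the times are constant modulo $r$, and $m_a$ is the gap spent near $x_a$, then for large $j$
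$$[z_j]=\sum_a m_a\langle x_a\rangle+\text{constant}.$$

**Proposition 1.3.** *Let $A\subseteq\mathrm{Fix}(f)$ and let $x\notin A$ be a regular fixed point. There are generators $\gamma_1,\dots,\gamma_k$ of $\pi_1(\Sigma\smallsetminus A,x)$ such that, for all large $n$, the elements $\gamma_it_x^n$ are represented in $M(A)$ by the orbits of distinct regular points of $\mathrm{Fix}(f^n)$. These points leave every finite set of periodic points as $n\to\infty$.*

*Proof.* By density, the union of a long stable segment and a long unstable segment through $x$ carries $\pi_1(\Sigma\smallsetminus A)$. The fundamental group of this union is generated by loops which run along one segment to an intersection point $h\neq x$ and return along the other. Apply (S1) and (S3) to each of the cycles $(h)$. ∎

**Proposition 1.4.** *There is a finite set $A_0$ of periodic points, containing the singularities, with the following property. If $f^r$ fixes $A\supseteq A_0$ pointwise and $r\mid n$, then the index of $z\in\mathrm{Fix}(f^n)\smallsetminus A$ depends only on $[z]\in H_1(M_r(A);\mathbb Q)$.*

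*Proof.* Let $S$ be the singular set. The index is determined by the orientation class $\omega\in H^1(M(S);\mathbb Z/2)$ of the unstable line field. Choose a regular periodic point $x$, of least period $d$, such that $f^d$ fixes $S$ pointwise, and pull $\omega$ back to $M_d(S)$.

Its integral Bockstein is Poincaré dual to a torsion class in $H_1(M_d(S),\partial)$, which must come from $H_1(M_d(S))$. By Proposition 1.3 this class is a combination of closed orbits. Deleting these orbits kills the Bockstein, so that $\omega$ becomes the reduction of an integral class. Let $A_0$ consist of $S$, $x$ and these orbits. If $f^r$ fixes $A\supseteq A_0$ pointwise then $d\mid r$, and the integral class pulls back to $M_r(A)$. ∎

The next proposition is a flat version of Fried's pair of pants [Fri83]; compare [DS19].

**Proposition 1.5.** *Let $v$ be a regular point and $E$ a finite invariant set. There are arbitrarily small neighbourhoods $D$ of $v$ with the following property. For some finite invariant set $B$ of regular points of $p$-power period, disjoint from $E$, there is a class $\xi_D\in H^1(M(B);\mathbb Z)$ such that*
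$$\xi_D[z]=\#\{0\leq s<n: f^sz\in D\}\qquad\text{for all }z\in\mathrm{Fix}(f^n)\smallsetminus B.$$

*Proof.* Choose points $y_0,y_1\notin E$ of $p$-power period at opposite corners of a small flat rectangle about $v$. Use coordinates in which $y_0=(0,0)$, $y_1=(1,1)$ and the first axis is unstable. Put $a=p^e$ and $b=(p-1)p^e$ for large $e$. Let $L_0$ and $L_1$ be the affine maps of the plane given by the germs of $f^a$ at $y_0$ and $f^b$ at $y_1$. Let $z_0$ be the fixed point of $L_1L_0$, and put $z_1=L_0z_0$.

As $e\to\infty$ we have $z_0\to(0,1)$ and $z_1\to(1,0)$. Since $f$ takes straight segments to straight segments,
$$f^a[y_0,z_0]=[y_0,z_1],\qquad f^b[y_1,z_1]=[y_1,z_0].$$
Thus $z_0$ has period dividing $p^{e+1}$. It lies outside $E$ for large $e$, because $(0,1)$ is not periodic. Let $B$ be the union of the orbits of $y_0$, $y_1$ and $z_0$. Let $D$ be the quadrilateral $y_0z_1y_1z_0$, including only the sides $[y_0,z_0]$ and $[y_1,z_1]$.

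Add to $D$ the strips swept out by these two sides under the suspension flow for times $a$ and $b$. This gives a 2-chain with boundary on the orbits through $B$, and we let $\xi_D$ be intersection with it. A passage through the interior of $D$ contributes one. An orbit segment lying in a strip may be pushed off to one side. Since $f$ preserves orientation, it then crosses $D$ at exactly one end of the strip. ∎

## 2 Drilling out periodic orbits

Let $\phi$ be a unipotent pseudo-Anosov map. Call a positive power $f$ of $\phi$ *large* if it fixes the set $A_0$ of Proposition 1.4 pointwise and rotates no singular prongs. Positive powers of a large power are large. Fix a large power $f$, and let $\Phi=\mathrm{Fix}(f)$ have $q$ elements.

Choose marked points $b_1,b_2,\dots$ in $\Sigma$. Let $B_k$ be the group of mapping classes fixing each of $b_1,\dots,b_k$ whose image in $\mathrm{Mod}(\Sigma)$ is a power of $f$. The exponent defines a degree, and $B_1=\pi_f$. By Section 1.1 the Birman exact sequences have exact pro-$p$ completions
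$$1\to F_k\to\widehat B_{k+1}\to\widehat B_k\to1,$$
where $F_k$ is the pro-$p$ fundamental group of $\Sigma\smallsetminus\{b_1,\dots,b_k\}$.

An ordered set $A$ of $k$ points of $\Phi$, moved to the marked points by an isotopy, gives an element $u_A\in B_k$ of degree one. We choose the isotopies so that $u_{A,z}$ lies over $u_A$. The preimage $\Pi_A$ of $\overline{\langle u_A\rangle}$ in $\widehat B_{k+1}$ is the pro-$p$ fundamental group of $M(A)$, and $u_{A,z}$ is the element $t_z$ of this group.

Call an element of $\widehat B_k$ of degree one *degenerate* if it is conjugate to the class of a homeomorphism which is the identity on a disc containing exactly two marked points.

**Proposition 2.1.** *For any ordering of $\Phi$, the element $u_\Phi$ is not degenerate.*

*Proof.* Suppose $u_\Phi$ is conjugate to such a homeomorphism $u$. An arc in the interior of the disc joining the two marked points sweeps out an annulus in the mapping torus of $u$. The dual cohomology class is non-zero on the fibre. It vanishes on every term of every $\mathcal R(u^n)$, since each Nielsen class contains a point off the arc. By Proposition 1.1 we obtain $\xi\colon\Pi_\Phi\to\mathbb Z_p$ which is non-zero on $F_q$ and vanishes on every class with non-zero coefficient in some $\mathcal R(u_\Phi^n)$.

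Choose a regular point $x\in\mathrm{Fix}(f^d)\smallsetminus\Phi$ for some $d$. Proposition 1.3 gives points $z_n\in\mathrm{Fix}(f^{dn})\smallsetminus\Phi$ with $[z_n]=n[x]+[\gamma]$ and $\xi(\gamma)\neq0$. These classes lie on distinct rays.

Compute $\mathcal R(u_\Phi^{dn})$ by blowing up each point of $\Phi$ to its circle of directions. The periodic orbits on these circles account for only finitely many rays. So for large $n$ every fixed point with rational homology class $[z_n]$ is interior, and all such points have the same index by Proposition 1.4. Hence the class of $t_{z_n}$ has non-zero coefficient. But $\xi[z_n]\neq0$ for large $n$. ∎

**Theorem 2.2.** *Let $A$ and $A'$ be ordered sets of $k\geq1$ points of $\Phi$, and suppose that $g\in\widehat B_k$ has degree zero and conjugates $u_A$ to $u_{A'}$. Then $A$ and $A'$ extend to orderings $\Phi_1$ and $\Phi_2$ of $\Phi$ such that some lift of $g$ to $\widehat B_q$ conjugates $u_{\Phi_1}$ to $u_{\Phi_2}$. Moreover*
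$$\prod_{x\in A}\mathrm{ind}(x)=\prod_{x\in A'}\mathrm{ind}(x).$$

*Proof.* Let $v\in\widehat B_l$ be conjugate to an element of $B_l$ of degree one. By Proposition 1.1 it has a well-defined trace $\mathcal R(v)$, equivariant under conjugation. This is a finite sum of $F_l$-conjugacy classes of elements of $\widehat B_{l+1}$ over $v$, each again conjugate to a discrete element. We may therefore iterate $\mathcal R$, at each stage taking classes under the kernel of the map to $\widehat B_k$.

If $v$ is degenerate then so is every term of $\mathcal R(v)$. Indeed each Nielsen class has a point outside a slightly smaller disc, and we may mark that point.

Next we claim that
$$\mathcal R(u_A)=\sum_{z\in\Phi\smallsetminus A}\mathrm{ind}(z)\,[u_{A,z}]+\text{degenerate terms}.$$
The remaining terms come from the blown-up circles, so they are lifts commuting with a peripheral element at some $b_i$. Isotope the map to be the identity near $b_i$. Such a lift is obtained by marking a point next to $b_i$ and applying a power of the Dehn twist about a curve enclosing the two points. It is therefore degenerate.

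It follows that, modulo degenerate terms,
$$\mathcal R^{q-k}(u_A)\equiv\Big(\prod_{z\in\Phi\smallsetminus A}\mathrm{ind}(z)\Big)\sum_{\Phi_1}[u_{\Phi_1}],$$
where $\Phi_1$ runs over the $(q-k)!$ orderings extending $A$. The product is non-zero, and no term of the sum is degenerate by Proposition 2.1. A lift of $g$ carries this expression to the corresponding one for $A'$. Comparing supports gives the first assertion, and comparing sums of coefficients gives the second. ∎

The case $k=1$ shows that there is no cancellation in $\mathcal R(f)$.

**Corollary 2.3.** *If $x,y\in\mathrm{Fix}(f)$ and $t_x,t_y$ are conjugate by $G$, then $\mathrm{ind}(x)=\mathrm{ind}(y)$. In particular $x$ and $y$ are both regular or both singular.*

## 3 Tori

**Theorem 3.1.** *Let $\phi$ be a unipotent pseudo-Anosov map and put $\Pi=\Pi_\phi$. No non-trivial element of $G$ commutes with an element of $\Pi$ of non-zero degree.*

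*Proof.* Suppose $\gamma\neq1$ commutes with such an element $c$. Choose the last $N$ containing $\gamma$. Replacing $\phi$ by some $\phi_N^r$ and $c$ by a $p$-adic power, we may assume that $\gamma\neq0$ in $H_1(G;\mathbb Z_p)$ and that $c$ has degree one. Put $T=\overline{\langle\gamma,c\rangle}\cong\mathbb Z_p^2$.

The group $\Pi$ is an orientable PD$^3$ group. Let $\xi\colon\Pi\to\mathbb Z_p$ be Poincaré dual to the image of $[T]$, and put $a=\xi(c)$. The Wang map $H_2(\Pi)\to H_1(G)$ kills $[G]$ and sends $[T]$ to $\pm[\gamma]$. So $\xi$ is not a multiple of the degree; that is, $\xi|_G\neq0$.

Let $V$ be a representation of a finite quotient of $\Pi$, and put $W_u=V\otimes\exp(u\xi)$ for small $u\in K$. For $u\neq0$ we have $H^0(G;W_u)=H^2(G;W_u)=0$. Thus the characteristic polynomial of $c$ on $H^1(G;W_u)$ is locally analytic in $u$. After enlarging $K$, we can choose a disc on which its distinct roots are analytic functions $\lambda_i(u)$ of constant multiplicity. The eigenvalues of $c$ on $W_u$ have the form $\zeta\exp(ua)$. Shrinking the disc, we may assume that each $\lambda_i$ agrees with one of these everywhere or nowhere.

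We claim that in the second case $\lambda_i$ is constant. Fix $u$ and put $\lambda=\lambda_i(u)$. Since $c$ generates a continuous action of $\mathbb Z_p$, we have $|\lambda-1|<1$. So for $k\geq1$ there is a continuous representation
$$U_k=W_u\otimes K[s]/(s-\lambda)^k$$
on which $g$ acts by $g\otimes s^{-\deg g}$. The operator $c-1$ is invertible on $U_k$, so $H^*(T;U_k)=0$. For $\alpha\in H^1(\Pi;U_k)$ and $\beta\in H^1(\Pi;U_k^*)$ we therefore have
$$\langle\xi\smile\alpha\smile\beta,[\Pi]\rangle=\pm\langle\alpha\smile\beta,[T]\rangle=0.$$
By duality $\xi\smile\alpha=0$. This product is the obstruction to lifting $\alpha$ to the coefficients $U_k\otimes(1+\varepsilon\xi)$.

The Wang sequence identifies $H^1(\Pi;U_k)$ with the kernel of $(c-\lambda)^k$ on $H^1(G;W_u)$, and likewise for $W_{u+\varepsilon}$. Hence every vector killed by $(c-\lambda)^k$ lifts to a vector of $H^1(G;W_{u+\varepsilon})$ killed by $(c-\lambda)^k$. Lift in this way a generator of each Jordan block of the generalised eigenspace $E_\lambda$. This identifies the corresponding summand of $H^1(G;W_{u+\varepsilon})$ with $E_\lambda\otimes K[\varepsilon]$, compatibly with $c$. Taking traces gives $d\lambda_i/du=0$, and the claim follows.

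By (1), the function
$$u\mapsto\sum_{z\in\mathrm{Fix}(\phi^n)}\mathrm{ind}(z)\,\mathrm{tr}(t_z\mid V)\exp(u\xi(t_z))$$
is now a linear combination of $1$ and $\exp(una)$. Exponentials are linearly independent and $V$ is arbitrary. So the indices sum to zero in every $\Pi$-conjugacy class on which $\xi\notin\{0,na\}$.

If $t_y$ and $t_z$ are conjugate in $\Pi$, then $t_y$ is $G$-conjugate to some $t_{\phi^iz}$. For large powers $\phi^n$, Corollary 2.3 therefore forces $\xi\langle z\rangle\in\{0,a\}$ for every $z\in\mathrm{Fix}(\phi^n)$. This covers all periodic points. But $\xi|_G\neq0$, so by Proposition 1.3 the numbers $\xi\langle z\rangle$ take infinitely many values. ∎

Put $\Lambda=\mathbb Z_p[\![G]\!]$, and let $\Pi$ act by conjugation on $\overline\Lambda=\Lambda/\mathbb Z_p\cdot1$.

**Corollary 3.2.** *We have $H_2(G;\overline\Lambda)=0$ and $H_1(G;\overline\Lambda)^\Pi=0$.*

*Proof.* By the Wang sequence it suffices to show that $H_2(H;\overline\Lambda)=0$ for $H=G$ and $H=\Pi$. The Pontrjagin dual of $\overline\Lambda$ is the union of the modules $C(Y)$ of locally constant $\mathbb Q_p/\mathbb Z_p$-valued functions on the compact sets $Y=G\smallsetminus N$.

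By Theorem 3.1 all stabilisers in $Y$ are isomorphic to $\mathbb Z_p$. By Shapiro's lemma a class in $H^2(H;C(Y))$ therefore vanishes on each orbit, and hence on an invariant clopen neighbourhood of each orbit. After refinement, finitely many such neighbourhoods partition $Y$, so the class is zero. ∎

## 4 Recovering a homeomorphism

Let $\phi,\phi'$ be unipotent pseudo-Anosov maps, and let $\psi\colon\Pi\to\Pi'$ be a degree-preserving isomorphism. Write $\mathrm{Per}(\phi)$ for the set of regular points of $p$-power period. Write $M_r(N,A)$ for the mapping torus of $\phi^r_N$ on the complement in $\Sigma_N$ of the preimage of $A$.

**Definition 4.1.** A *correspondence* for $\psi$ is a bijection $\beta\colon P\to P'$, between cofinite subsets of $\mathrm{Per}(\phi)$ and $\mathrm{Per}(\phi')$, satisfying two conditions.

**(C1)** For each power $n$ of $p$, the map $\beta$ takes $P\cap\mathrm{Fix}(\phi^n)$ onto $P'\cap\mathrm{Fix}(\phi'^n)$, and $\psi(t_{x,n})$ is $G$-conjugate to $t_{\beta x,n}$.

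By Theorem 3.1, $\beta$ then has a unique lift to the points of $\widehat\Sigma$ over $P$ such that $\psi(t_{x,n})=t_{\beta x,n}$. This lift satisfies $\beta(gx)=\psi(g)\beta(x)$ for $g\in G$, so it descends to each $\Sigma_N$.

**(C2)** For every $N$, every finite non-empty $A\subseteq P$ and every sufficiently large power $r$ of $p$, there is an isomorphism
$$H_1(M_r(N,A);\mathbb Q_p)\to H_1(M'_r(N,\beta A);\mathbb Q_p)$$
taking $\langle z\rangle$ to $\langle\beta z\rangle$ for all $z\in\Sigma_N$ over $P\smallsetminus A$.

**Theorem 4.2.** *Let $\beta$ be a correspondence for $\psi$ and let $x_0\in P$. There are an element $g\in\Pi'$ and a homeomorphism $h$, conjugating a power of $\phi$ to the same power of $\phi'$, such that $h(x_0)=\beta x_0$ and the automorphism $\gamma\mapsto g^{-1}\psi(\gamma)g$ of $G$ is induced by $h$.*

*Proof.* By Proposition 1.3 there is a power $n_0$ of $p$ such that $\pi_{\phi^{n_0}}$ is generated by finitely many elements $t_{x,n_0}$, where the points $x\in\widetilde\Sigma$ have distinct images in $P$ and one of these images is $x_0$. Since $P$ is dense, we can enlarge this set to a cyclic sequence $x_1,\dots,x_k\in\widetilde\Sigma$ such that:

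- the unstable leaf of $x_i$ meets the stable leaf of $x_{i+1}$;
- the images of the $x_i$ are distinct points of $P$; and
- $k>1$ is a power of $p$.

Let $X$ be the set of images, and put $X'=\beta X$. Choose a power $e$ of $p$ such that $f=\phi^e$ fixes $X$ pointwise, and put $f'=\phi'^e$. In the rest of the proof $t_x$ means $t_{x,e}$.

Put $m=p^j$. For large $j$, (S1) gives a fixed point $w_j\in\widetilde\Sigma$ of
$$t_{x_k}^m\cdots t_{x_1}^m.$$
Its image lies in $P\cap\mathrm{Fix}(f^{km})$ and follows a cycle which visits each point of $X$ once, for time $m$. We will show that $\beta w_j$ behaves in the same way, passing freely to subsequences.

*Step 1: the time spent near $X'$.* Fix $N$ and a large power $r$ of $p$. Apply Proposition 1.5 to $f'^r_N$ and a small neighbourhood $D$ of $\beta x_i\in\Sigma_N$, choosing $B$ to lie over $P'\smallsetminus X'$. After a further cyclic cover, (C2) transports $\xi_D$ to a class $\xi$ on the other side, and the orbits deleted there miss the preimage of $X$.

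The neighbourhood $D$ contains $\beta x_i$ and no other $\beta x_a$. So (S3), applied to $w_j$, gives for large $j$
$$\xi_D[\beta w_j]=\xi[w_j]=m/r+\text{constant}.\tag{2}$$
The left side counts the visits of $\beta w_j$ to $D$ during $km/r$ iterates of $f'^r_N$. For $N=G$ the argument also applies with $r=1$. By (S2) we may therefore assume that $\beta w_j$ follows a cycle on $X'$, and this cycle visits every point of $X'$.

*Step 2: each point is visited once.* Suppose the cycle visits $\beta x\in X'$ twice. Cut it there into two cycles, keeping all the times $s_a$. By (S1) these are followed by sequences $z^1_j,z^2_j\in\mathrm{Fix}(f'^{km})$. Each of them waits near $\beta x$ while the other travels with $\beta w_j$. Hence for large $j$
$$[\beta w_j]+[\beta x]=[z_j^1]+[z_j^2]$$
in the homology of any fixed $M'_r(G,A')$ with $A'\subseteq P'\smallsetminus X'$. Here all four orbits are taken with the same length.

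Put $w^i_j=\beta^{-1}z^i_j$. By (C2) the corresponding relation holds between $w_j$, $x$, $w^1_j$ and $w_j^2$. Let $D$ be any neighbourhood given by Proposition 1.5 for $f$, with $B\subseteq P\smallsetminus X$. For large $j$, the points $w_j^1$ and $w_j^2$ together visit $D$ exactly as often as $w_j$ and $x$ do.

First take such neighbourhoods about the points of $X$. This shows that both sequences $w^i_j$ satisfy the hypothesis of (S2). Neither lies in $X$, so we may assume that both follow cycles.

Next take $D$ about a point $h_a$ of any of the three cycles, so small that its closure contains no other point of $X$ or of the orbits in these cycles. The number of visits to $D$ is then the multiplicity of the orbit of $h_a$. So the orbits making up the cycle of $w_j$ are partitioned into two non-empty cycles. This is impossible, since that cycle visits each point of $X$ once.

*Step 3: passing to the limit.* By (2) the gaps in the cycle followed by $\beta w_j$ are $m+O(1)$. After taking a subsequence and replacing the $h_a$ by iterates, we may assume that they equal $m$. Lift the cycle to $\widetilde\Sigma$, one leaf at a time. We obtain points $y_1,\dots,y_k\in\widetilde\Sigma$, one over each point of $X'$, and an element $\gamma\in\Gamma$, all independent of $j$, such that
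$$\gamma\,t_{y_k}^m\cdots t_{y_1}^m$$
fixes a point $v_j\in\widetilde\Sigma$ over the $f'$-orbit of $\beta w_j$. Write $\beta w_j=g_jv_j$ in $\widehat\Sigma$, with $g_j\in G\pi_{f'}$. We may assume that $g_j\to g\in\Pi'$. Now
$$\psi(t_{x_k}^m\cdots t_{x_1}^m)=g_j\,\gamma\,t_{y_k}^m\cdots t_{y_1}^m\,g_j^{-1},$$
and $m\to0$ in $\mathbb Z_p$. Therefore $\gamma=1$.

Fix $N$ and $r$ as in Step 1. For large $j$ the image of $v_j$ in $\Sigma_N$ follows a cycle of $f'^r_N$ through the images of the $y_a$. The homeomorphisms of $\Sigma_N$ induced by the $g_j$ commute with $f'^r_N$, and are finite in number modulo its powers. So $\beta w_j$ spends all but a bounded time near the images of the $g_jy_a$.

Given $i$, let $y$ be the point $y_a$ in the same fibre as $\beta x_i$, and write $\beta x_i=c_iy$ with $c_i\in G$. Comparison with (2) shows that $g_jy$ and $c_iy$ have the same image in $\Sigma_N$ for large $j$. Thus $g_j\in Nc_i\langle t_y\rangle$. Since $N$ is arbitrary, $g\in c_i\overline{\langle t_y\rangle}$. For the generators chosen at the outset, this gives
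$$g^{-1}\psi(t_{x_i,n_0})g=g^{-1}c_i\,t_{y,n_0}\,c_i^{-1}g=t_{y,n_0}.$$

Hence $g^{-1}\psi(\cdot)g$ embeds $\pi_{\phi^{n_0}}$ in $\pi_{\phi'^{n_0}}$, preserving degree. An injective endomorphism of $\Gamma$ is an automorphism. So this embedding is induced by a lift of a homeomorphism $h$ conjugating $\phi^{n_0}$ to $\phi'^{n_0}$. The lift takes the unique fixed point of $t_{x_i,n_0}$ to that of $t_{y,n_0}$, whence $h(x_0)=\beta x_0$. ∎

Applying this theorem to the identity automorphism, we can separate Nielsen classes.

**Theorem 4.3.** *Let $\theta$ be saturated, and let $x,y\in\mathrm{Fix}(\theta^n)$ with $x$ regular. If $t_{x,n}$ and $t_{y,n}$ are $G$-conjugate, then $y=\theta^ix$ for some integer $i\in n\mathbb Z_p$. In particular, if $n$ is a power of $p$ then $x=y$.*

*Proof.* Take a large power $f=\theta^{n'}$ with $n\mid n'$. Apply Theorem 2.2 successively to $f,f^p,f^{p^2},\dots$, beginning with $A=(x)$ and $A'=(y)$. We obtain nested permutations of the sets $\mathrm{Fix}(f^{p^j})$, realised by compatible conjugators. By Corollary 2.3 their union restricts to a permutation $\beta$ of $\mathrm{Per}(f)$. It sends $x$ to $y$ and satisfies (C1) for the identity of $\Pi_f$.

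To check (C2), let $A\subseteq\mathrm{Per}(f)$ have $k$ elements, and work with a power $f^r$ fixing $A$ pointwise. Forgetting the other marked points gives a conjugator $g_A$ from $u_A$ to $u_{\beta A}$. Since $F_k\to G$ is onto, $g_A$ has a lift $\tilde g\in\widehat B_{k+1}$ which becomes trivial when the first $k$ points are forgotten. Conjugation by $\tilde g$ is then an isomorphism $\Pi_A\to\Pi_{\beta A}$ commuting with the projections to $\Pi_f$.

For $z\in\mathrm{Per}(f)\smallsetminus A$, compatibility provides another lift of $g_A$ which conjugates $t_z$ to $t_{\beta z}$. The two lifts differ by an element of $F_k$. So our isomorphism takes $t_z$ to an $F_k$-conjugate of $t_{\beta z}$, for all $z$ simultaneously. Restricting to the open subgroups corresponding to $N$ and abelianising gives (C2).

Theorem 4.2 now gives a homeomorphism $h$ with $h(x)=y$, which commutes with a power of $\theta$ and whose class lies in $\overline{\langle f\rangle}$. By saturation this class is $\theta^i$ for an integer $i\in n'\mathbb Z_p$. By the uniqueness recalled in Section 1.2, $h=\theta^i$. ∎

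## 5 Invariance of linking

In Theorem 4.3 condition (C2) came from braid groups. A general automorphism of $G$ comes with no action on these, so we need another argument.

Let $f,f'$ be unipotent pseudo-Anosov maps and $\psi\colon\Pi\to\Pi'$ a degree-preserving isomorphism. Let $x\mapsto x'$ be a bijection between finite non-empty sets $A,A'$ of regular fixed points, such that $\psi(t_x)$ is $G$-conjugate to $t_{x'}$.

**Theorem 5.1.** *There is a degree-preserving isomorphism $\iota\colon H_1(M(A);\mathbb Z_p)\to H_1(M'(A');\mathbb Z_p)$ with the following property. Let $n$ be a power of $p$, and let $\mathfrak c$ be a $G$-conjugacy class of degree $n$ containing no $t_{x,n}$ with $x\in A$. Then*
$$\iota\Big(\sum_{z\in\mathrm{Fix}(f^n),\ t_z\in\mathfrak c}\mathrm{ind}(z)[z]\Big)=\sum_{z'\in\mathrm{Fix}(f'^n),\ t_{z'}\in\psi\mathfrak c}\mathrm{ind}(z')[z'].$$

Let $F$ be the pro-$p$ fundamental group of $\Sigma\smallsetminus A$. It is free, and has the presentation
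$$F=\Big\langle a_i,b_i,\mu_x\ \Big|\ \prod_i[a_i,b_i]\prod_{x\in A}\mu_x\Big\rangle.$$
Let $R$ be the kernel of $F\to G$. Taking the limit of the homology of the punctured covers $\Sigma_N$ shows that $R^{\rm ab}$ is the completed permutation module on the preimage $\widehat A\subseteq\widehat\Sigma$ of $A$. It is thus a free $\Lambda$-module on the $\mu_x$. Each $\mu_x$ selects a lift of $x$ to $\widehat\Sigma$, which we use to define $t_x$. Choose peripheral generators $\mu'_x\in F'$ which select lifts of the $x'$ with $t_{x'}=\psi(t_x)$.

We first lift $\psi$ by successive approximation, as in [Lab67] and [Wil17, Section 3]. Let $\psi$ act on $H_2(G;\mathbb Z_p)$ by the unit $\chi$.

**Proposition 5.2.** *The automorphism $\psi|_G$ lifts to an isomorphism $F\to F'$ taking each $\mu_x$ to an $R'$-conjugate of $(\mu'_x)^\chi$.*

*Proof.* Send $a_i$ and $b_i$ to arbitrary lifts of their images under $\psi$, and $\mu_x$ to $(\mu'_x)^\chi$. Let $\rho\in R'$ be the image of the relator. Write $L_k=\gamma_kR'/\gamma_{k+1}R'$ for the lower central quotients, and let $I\subseteq\Lambda$ be the augmentation ideal. The map $H_2(G)\to L_1/IL_1$ sends $[G]$ to $-\sum\mu'_x$. So the product of commutators has image $-\chi\sum\mu_x'$, and the class of $\rho$ lies in $IL_1$.

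Suppose $\rho\in\gamma_kR'$. Multiplying the images of the $a_i$ and $b_i$ by elements of $\gamma_kR'$ changes the class of $\rho$ by an arbitrary element of $IL_k$. Indeed the change is given by the Fox derivatives of the surface relator, and their cokernel is $H^2(G;L_k)=L_k/IL_k$.

For $k\geq2$, the quotient $L_k/IL_k$ is spanned by the brackets $[\mu'_x,L_{k-1}]$. So we can first move the class of $\rho$ into $IL_k$ by conjugating the images of the $\mu_x$ by elements of $\gamma_{k-1}R'$.

For every $k$ we can therefore push $\rho$ into $\gamma_{k+1}R'$. The corrections converge to give a homomorphism $F\to F'$. It is onto, and the two free groups have the same rank, so it is an isomorphism. ∎

*Proof of Theorem 5.1.* Identify $F$ with $F'$ by Proposition 5.2, and $\Pi$ with $\Pi'$ by $\psi$. Choose elements $\tau\in\Pi_A$ and $\tau'\in\Pi'_{A'}$ of degree one with the same image in $\Pi$. Let them act on $F$ by the automorphisms $a$ and $a'$.

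These automorphisms agree on $G$. They also agree on $R^{\rm ab}$, because $x\mapsto x'$ extends to a $\Pi$-equivariant bijection $\widehat A\to\widehat{A'}$. On $E=F/[R,R]$ they therefore differ by a cocycle $G\to R^{\rm ab}$. Poincaré duality gives $H^1(G;\Lambda)=0$, so after multiplying $\tau'$ by an element of $R$ we may assume that they agree on $E$. Sending $\tau$ to $\tau'$ now identifies
$$\Pi_A/[R,R]=\Pi'_{A'}/[R,R]=:\mathcal E.$$
Let $\iota$ be the induced map on abelianisations. We prove the formula for $n=1$; the same argument applies to $\tau^n$ and $\tau'^n$.

Put $\kappa=a'^{-1}a$. It acts trivially on $E$, and $\kappa(\mu_x)=r_x\mu_xr_x^{-1}$ for some $r_x\in F$. Since $R^{\rm ab}$ is free over $\Lambda$, we have $r_x\in R$. Write $r_x=\sum_y\delta_{xy}\mu_y$ in $R^{\rm ab}$, with $\delta_{xy}\in\Lambda$.

*Step 1: the action of $\kappa$ on cocycles.* Let $V$ be a representation of a finite quotient of $G$, and let $\eta\in Z^1(F;\mathrm{End}\,V)$. Let $V_\eta$ be $V[\varepsilon]$ with $g$ acting as $(1+\varepsilon\eta(g))g$. This representation factors through $E$, as does every cocycle with values in $V$. So $\alpha\mapsto\alpha\circ\kappa$ is an automorphism of $Z^1(F;V_\eta)$ of the form $1+\varepsilon\nu$, where $\nu$ is an endomorphism of $Z^1(F;V)$.

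If $\alpha(R)\subseteq\varepsilon V$ then $\alpha|_R$ is a homomorphism, and $\alpha$ factors through $E$. Thus $\nu$ kills $Z^1(G;V)$. Evaluation on the $\mu_x$ embeds $Z^1(F;V)/Z^1(G;V)$ in $V^A$, with cokernel $H^2(G;V)$. From the identity
$$\alpha(r\mu r^{-1})-\alpha(\mu)=(r-1)\alpha(\mu)+(1-r\mu r^{-1})\alpha(r)$$
we obtain
$$(\nu\alpha)(\mu_x)=\eta(r_x)\alpha(\mu_x)-\eta(\mu_x)\sum_y\delta_{xy}\alpha(\mu_y).\tag{3}$$
If $V^G=0$ then the cokernel vanishes, and so
$$\mathrm{tr}\,\nu=\sum_x\mathrm{tr}\big(\eta(r_x)-\eta(\mu_x)\delta_{xx}\mid V\big).\tag{4}$$

*Step 2: a determinant.* We use a form of the Dennis trace of a Fox Jacobian. Let $C$ be the $\Lambda$-bimodule of locally constant functions $G\to\mathbb Z_p$, with $F$ acting by conjugation. Identify a function $c$ on a finite quotient $Q$ with $\sum c(q)q\in\mathbb Z_p[Q]$. It acts on the regular representation $V=\mathbb Q_p[Q]$ with trace $|Q|\,c(1)$. Put $Z^1(F;C)=\bigcup_QZ^1(F;\mathbb Z_p[Q])$, which is a finite direct sum of copies of $C$.

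Let $\eta\in Z^1(F;C)$. Two bases $\mathbf e_1,\mathbf e_2$ of $F$ give two coordinate systems on $Z^1(F;V_\eta)$. They differ by the Fox Jacobian $J_0+\varepsilon J_1$, where $J_0$ is invertible over $\Lambda$ and $J_1$ has entries in $C$. Define
$$\Delta(\mathbf e_1,\mathbf e_2)(\eta)=\mathrm{tr}(J_1J_0^{-1})(1)\in\mathbb Z_p.$$
This is linear in $\eta$ and independent of $Q$. It equals $|Q|^{-1}$ times the logarithmic $\varepsilon$-derivative of the determinant of the change of coordinates. Consequently:

- $\Delta(\mathbf e_1,\mathbf e_3)=\Delta(\mathbf e_1,\mathbf e_2)+\Delta(\mathbf e_2,\mathbf e_3)$;
- $\Delta$ vanishes on coboundaries, and is natural under automorphisms of $F$ preserving $R$;
- for an elementary Nielsen transformation, $\Delta(\eta)$ is $0$ or $\pm\eta(g)(1)$ for some $g\in F$.

For any basis $\mathbf e$ we have $\Delta(\mathbf e,\kappa\mathbf e)(\eta)=|Q|^{-1}\mathrm{tr}\,\nu$. If every value of $\eta$ has sum zero over $Q$, the trivial summand of $V$ contributes nothing, and (4) gives
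$$\Delta(\mathbf e,\kappa\mathbf e)(\eta)=\sum_x\big(\eta(r_x)-\eta(\mu_x)\delta_{xx}\big)(1).\tag{5}$$
A linear form $C\to\mathbb Z_p$ killing all functions of sum zero is a translation-invariant measure. Its value on an open subgroup is divisible by every power of $p$, so it is zero. Hence (5) holds for every $\eta$. Taking $Q=1$, we see that (4) also holds for the trivial representation.

*Step 3: the elements $\delta_{xx}$.* Now restrict $\Delta$ to cocycles with values in $C_0=\{c:c(1)=0\}$. The $\mathbb Z_p$-dual of $C_0$ is $\overline\Lambda$, so $\Delta$ takes values in $H_1(F;\overline\Lambda)$. It now vanishes on Nielsen transformations.

Let $\mathbf e$ and $\mathbf e'$ be bases of the discrete groups $\pi_1(\Sigma\smallsetminus A)$ and $\pi_1(\Sigma\smallsetminus A')$. The automorphisms $a$ and $a'$ are limits of automorphisms of these respective groups. So $\Delta(\mathbf e,a\mathbf e)=\Delta(\mathbf e',a'\mathbf e')=0$. Put $d=\Delta(\mathbf e,\mathbf e')$. Additivity gives $\Delta(a'\mathbf e,a\mathbf e)=a'_*d-d$, and therefore
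$$\Delta(\mathbf e,\kappa\mathbf e)=d-(a'_*)^{-1}d.\tag{6}$$

By Corollary 3.2 the five-term sequence takes the form
$$0\to\overline\Lambda^{\,A}\to H_1(F;\overline\Lambda)\to H_1(G;\overline\Lambda)\to0.$$
Here $a'$ acts on the summand indexed by $x$ as conjugation by $t_x$. By (5), the left side of (6) is the element $(-\delta_{xx}^*)_x$ of $\overline\Lambda^{\,A}$, where $*$ is induced by inversion in $G$. So the image of $d$ in $H_1(G;\overline\Lambda)$ is $\Pi$-invariant, and vanishes by Corollary 3.2. Thus $d\in\overline\Lambda^{\,A}$, and (6) shows that
$$\delta_{xx}=c_x+\sigma_x-t_x\sigma_xt_x^{-1}\qquad\text{for some }c_x\in\mathbb Z_p,\ \sigma_x\in\Lambda.\tag{7}$$

*Step 4: comparison of traces.* Let $\xi\colon\mathcal E\to\mathbb Z_p$ be a homomorphism, and let $V$ be an absolutely irreducible representation of a finite quotient of $\Pi$. Then $V_\xi=V\otimes(1+\varepsilon\xi)$ is a representation of $\mathcal E$. Compute the Lefschetz numbers of $\tau$ and $\tau'$ on the complex $V_\xi\to Z^1(F;V_\xi)$. The two actions agree on the first term, and $\tau'=\tau(1+\varepsilon\nu)$ on the second. So the Lefschetz numbers differ by $\varepsilon\,\mathrm{tr}(\tau\nu)$.

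On $Z^1(F;V)/Z^1(G;V)\subseteq V^A$, the element $\tau$ acts in coordinate $x$ by $t_x$. Hence
$$\mathrm{tr}(\tau\nu)=\sum_x\mathrm{tr}\big(t_x(\xi(r_x)-\xi(\mu_x)\delta_{xx})\mid V\big)=\sum_x\big(\xi(r_x)-\xi(\mu_x)c_x\big)\,\mathrm{tr}(t_x\mid V).$$
The first equality follows from (3) if $V^G=0$. Otherwise $V$ is one-dimensional with trivial $G$-action, and it follows from (4). The second equality follows from (7).

Now apply (1) to the two blown-up surfaces. Fixed points on the boundary contribute only multiples of the $\mathrm{tr}(t_x\mid V)$. Comparing coefficients of $\varepsilon$, we find that
$$\sum_{z\notin A}\mathrm{ind}(z)\,\xi[z]\,\mathrm{tr}(t_z\mid V)-\sum_{z'\notin A'}\mathrm{ind}(z')\,\xi[z']\,\mathrm{tr}(t_{z'}\mid V)$$
is a linear combination of the $\mathrm{tr}(t_x\mid V)$, with coefficients independent of $V$. Characters separate conjugacy classes, so the total coefficient of $\mathfrak c$ is zero. Since $\xi$ is arbitrary, the theorem follows. ∎

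## 6 Rigidity and the pro-$p$ curve complex

We now allow $\Sigma$ to have boundary. Let $\mathrm{Out}_\partial(G)$ be the group of outer automorphisms which permute the conjugacy classes of the peripheral subgroups.

Let $\overline\Sigma_N$ be the closed surface obtained by capping off $\Sigma_N$. Write its pro-$p$ fundamental group as $\overline N=N/J_N$. The subgroup $J_N$ is preserved by $\mathrm{Out}_\partial(G)$.

For deep $N$ every boundary curve has large order in $G/N$. The quotient of $\overline\Sigma_N$ by the deck group is then a hyperbolic orbifold, and pseudo-Anosov maps of $\Sigma$ lift to pseudo-Anosov maps of $\overline\Sigma_N$. The deck group embeds in $\mathrm{Out}(\overline N)$, so $\overline N$ has trivial centraliser in $G/J_N$. An essential non-peripheral simple closed curve has infinite order in the orbifold group. After one further mod-$p$ homology cover, its elevations are therefore non-separating in $\overline\Sigma_N$.

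**Theorem 6.1.** *Let $\phi$ be pseudo-Anosov. If $1\neq\gamma\in G$ is conjugate to $\phi^n(\gamma)$ for some $n\neq0$, then $\gamma$ is conjugate into a peripheral subgroup.*

*Proof.* The closed case is Theorem 3.1, applied to a unipotent power. Suppose that $\Sigma$ has boundary and $\gamma$ is not peripheral. By compactness, $\gamma$ is not conjugate into a peripheral subgroup modulo some deep $N$.

Put $H=N\overline{\langle\gamma\rangle}$. No peripheral element of $H$ generates $H/N$, so the quotient $H\to H/N\overline{\langle\gamma^p\rangle}$ kills all such elements. Thus $\gamma$ survives in the pro-$p$ fundamental group of the capped cover corresponding to $H$, which is torsion-free. A power of $\gamma$ lying in $N$ is therefore non-trivial in $\overline N$. Its conjugacy class there is periodic under a lift of $\phi$, contrary to the closed case. ∎

The points of $\gimel(\Sigma)$ are equivalence classes of certain non-trivial actions of $G$ on pro-$p$ trees, with finite quotient and edge stabilisers $\mathbb Z_p$. All we need about them is [Wil17, Theorem 4.6(3)]: every point is carried by some element of $\mathrm{Out}_\partial(G)$ to the pro-$p$ tree dual to a multicurve on $\Sigma$.

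**Theorem 6.2.** *A pseudo-Anosov map has no periodic point in $\gimel(\Sigma)$. Consequently a subgroup of $\mathrm{Mod}(\Sigma)$ has a finite orbit in $\gimel(\Sigma)$ if and only if it has a finite orbit in the ordinary curve complex.*

*Proof.* Suppose a power of $\phi$ fixes a point. Then a conjugate of that power in $\mathrm{Out}_\partial(G)$, represented by an automorphism $a$, preserves the tree $T$ dual to a multicurve. Choose a deep $N$ such that an elevation $\gamma\in N$ of one of the curves is non-separating in $\overline\Sigma_N$. Passing to a power, we may assume that $a$ acts trivially on the finite graph $N\backslash T$.

Then $a(\gamma)$ is $N$-conjugate to $\gamma^\lambda$ for some $\lambda\in\mathbb Z_p^\times$. Moreover $a$ fixes the class in $H^1(\overline N;\mathbb Z_p)$ defined by the corresponding edge of $N\backslash T$. This class is Poincaré dual to $[\gamma]\neq0$. Since $a$ is conjugate to an orientation-preserving map, it acts trivially on $H^2(\overline N;\mathbb Z_p)$. So it fixes $[\gamma]$, and $\lambda=1$. As $\gamma$ is not peripheral, this contradicts Theorem 6.1.

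The last statement follows because an infinite subgroup preserving no multicurve contains a pseudo-Anosov map [Iva92], and the curve complex embeds equivariantly in $\gimel(\Sigma)$ [Wil17, Theorem 4.6(1)]. ∎

We come to the main theorem.

**Theorem 6.3.** *Let $\phi$ be pseudo-Anosov, let $\psi\in\mathrm{Out}_\partial(G)$, and suppose that $\phi'=\psi\phi\psi^{-1}$ lies in $\mathrm{Mod}^\pm(\Sigma)$. Then $\psi=hc$ for some $h\in\mathrm{Mod}^\pm(\Sigma)$ and $c\in\overline{\langle\phi\rangle}$. In particular $\phi'=h\phi h^{-1}$.*

The class $\phi'$ acts trivially on $H^2(\overline N;\mathbb Z_p)$, so it preserves orientation. By Theorem 6.1 it has no periodic essential non-peripheral curve, so it is pseudo-Anosov. It suffices to prove the theorem for a power of $\phi$. We may therefore assume that both maps act trivially on $H_1(\Sigma;\mathbb F_p)$. Now $\Pi_\phi$ is the preimage of $\overline{\langle\phi\rangle}$ in $\mathrm{Aut}(G)$, so a representative of $\psi$ induces a degree-preserving isomorphism $\Pi_\phi\to\Pi_{\phi'}$.

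*Proof of Theorem 6.3, closed case.* Write $\phi=\theta^\ell$ and $\phi'=\theta'^{\ell'}$, with $\theta,\theta'$ saturated and $\ell,\ell'$ prime to $p$. We first show that $\ell=\ell'$.

Let $n$ be a power of $p$, and let $x\in\mathrm{Fix}(\phi^n)$ be regular. The points $y$ with $t_y$ conjugate to $t_x$ by $G$ form exactly the $\theta^n$-orbit of $x$. One inclusion is Theorem 4.3. The other holds because $t_x$ commutes with its $\ell$th root, which lies over $\theta^n$. So the coefficient of $[t_x]$ in $\mathcal R(\phi^n)$ has modulus at most $\ell$, with equality when $x$ has least $\theta$-period $\ell n$.

The number of classes with equality is unbounded in $n$, whereas boundedly many classes contain a singular point. Proposition 1.1 gives $\ell\leq\ell'$, and by symmetry $\ell=\ell'$. Taking $\ell$th roots in $\overline{\langle\phi'\rangle}$ gives $\psi\theta\psi^{-1}=\theta'$.

Next we construct a correspondence for $\psi\colon\Pi_\theta\to\Pi_{\theta'}$. Remove from $\mathrm{Per}(\theta)$ every $x$ such that, for some power $n$ of $p$, the element $\psi(t_{x,n})$ is $G$-conjugate to $t_{y,n}$ with $y$ singular. By Theorem 4.3 each singularity accounts for at most one such $x$. Call the remaining set $P$, and define $P'$ symmetrically.

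For $x\in P\cap\mathrm{Fix}(\theta^n)$, Theorem 4.3 shows that $[t_x]$ has coefficient $\pm1$ in $\mathcal R(\theta^n)$. By Proposition 1.1, $\psi(t_x)$ is $G$-conjugate to $t_{\beta x}$ for some $\beta x\in\mathrm{Fix}(\theta'^n)$. By Theorem 4.3 again, $\beta x$ is unique and lies in $P'$. This defines a bijection satisfying (C1).

For (C2), apply Theorem 5.1 to $\theta_N^r$ and $\theta'^r_N$, with the preimages of $A$ and $\beta A$ as the deleted sets. Let $z\in\Sigma_N$ lie over $P\smallsetminus A$. If $t_y$ is $N$-conjugate to $t_z$, then $y$ and $z$ have the same image in $\Sigma$ by Theorem 4.3, and then $y=z$ by Theorem 3.1. The same holds for $\beta z$. So each sum in Theorem 5.1 has a single term, and $\iota[z]=\pm[\beta z]$. Comparing degrees shows that the sign is positive.

Theorem 4.2 now gives $\psi=\theta'^sh$ for a mapping class $h$ and some $s\in\mathbb Z_p$. Hence $\psi=h\theta^s$, and $\theta^s\in\overline{\langle\phi\rangle}$. ∎

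*Proof of Theorem 6.3, bounded case.* Take $N$ deep and $r$ a large power of $p$. Then $\psi$ conjugates $\phi_N^r$ to $\phi'^r_N$ in $\mathrm{Out}(\overline N)$. By the closed case, for some $s\in r\mathbb Z_p$ a representative of $\psi\phi^{-s}$ acts on $\overline N$ as a homeomorphism $\tilde h$ conjugating these two maps.

The class of $\tilde h$ normalises the deck group. Deck transformations commute with both maps, so by the uniqueness in Section 1.2 the homeomorphism $\tilde h$ itself normalises the deck group. It therefore descends to the orbifold, and defines a class $h\in\mathrm{Mod}^\pm(\Sigma)$ conjugating $\phi^r$ to $\phi'^r$. Since $\overline N$ has trivial centraliser, $\psi=h\phi^s$ in $\mathrm{Out}(G/J_N)$.

The mapping classes taking the foliations of $\phi$ to those of $\phi'$ lie in finitely many cosets $h\langle\phi\rangle$. So one $h$ serves for infinitely many $N$. Since $J_N\leq N$, compactness gives $\psi\in h\overline{\langle\phi\rangle}$. ∎

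**Corollary 6.4.** *Let $\phi$ be pseudo-Anosov.*

1. *The centraliser of $\phi$ in $\mathrm{Out}_\partial(G)$ contains $\overline{\langle\phi\rangle}$ with finite index.*
2. *Suppose $\Sigma$ is closed and $\phi'$ is a mapping class not conjugate to $\phi$ in $\mathrm{Mod}^\pm(\Sigma)$. Then $\phi$ and $\phi'$ are not conjugate in $\mathrm{Out}(Q)$ for some characteristic finite $p$-group quotient $Q$ of $\Gamma$.*
3. *Suppose $\Sigma$ is closed and $\phi,\phi'$ are unipotent. Then every degree-preserving isomorphism $\Pi_\phi\to\Pi_{\phi'}$ is, up to an inner automorphism, induced by a homeomorphism of the mapping tori.*

*Proof.* Part 1 follows from Theorem 6.3 because the centraliser of $\phi$ in $\mathrm{Mod}^\pm(\Sigma)$ is virtually cyclic. Part 2 follows by compactness from $\mathrm{Out}(G)=\varprojlim\mathrm{Out}(G/N)$. For part 3, the factor $c$ is induced by an inner automorphism of $\Pi_\phi$, and the isomorphism is determined by its restriction to $G$. ∎

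*Remark.* The condition on degrees in part 3 cannot be omitted. If $\phi$ is unipotent and $\ell>1$ is prime to $p$, then the mapping tori of $\phi$ and $\phi^\ell$ have isomorphic pro-$p$ fundamental groups but different volumes.
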